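\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Zpb}{\overline{\mathbb Z}_p}\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}\newcommand{\om}{\omega}\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\newtheorem{Thm}{Theorem}[subsection]
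\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\newtheorem{Int}{}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Dimension of big Hecke algebras of Hilbert--Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Emerton's dimension conjecture for the group $\Sp_{2n}$ over a totally real field $F$: at small tame level, every irreducible component of the Hecke algebra of completed cohomology has dimension $1+n(n+1)[F:\Q]$, for every prime $p$ and every residual representation. In place of the infinite fern, the lower bound uses an interpolation determinant built from Hecke eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{Int}
{\bf The case of modular forms.} (a) Fix a prime $p$ and a tame level. The Hecke operators away from $p$ and the level, acting on modular forms of all weights at once, topologically generate a semilocal $\Z_p$-algebra, called the {\em big Hecke algebra}. The infinite fern of Gouv\^ea and Mazur \cite{GM} shows that its irreducible components have dimension at least $4$, and Emerton conjectured equality (see \cite{Em1}). This was recently proved by Zhang \cite{Zh} for $p>3$, and in \cite{OAI} for $p=2$.

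\smallskip

(b) For any reductive group $G$ over $\Q$, one defines a big Hecke algebra using the $p$-power torsion cohomology of its locally symmetric spaces. {\em Emerton's dimension conjecture} (see \cite[Section~3.1]{Em2}, compare \cite{CE}) predicts that its local factors have dimension
\[
1+\dim B-l_0 .
\]
Here $B$ is a Borel subgroup of $G_{\C}$, and the defect $l_0$ vanishes when $G$ is semisimple and $G(\mathbb R)$ has discrete series.
\end{Int}

In this paper we prove this formula for split symplectic groups of any rank over totally real fields.

\begin{Int}\label{setup}
{\bf The symplectic case.} (a) Let $F$ be a totally real field, let $n\geq 1$, and set
\[
G:=\Res_{F/\Q}\Sp_{2n},\qquad N:=2n+1,\qquad b:=\dim B=n(n+1)[F:\Q],\qquad d:=b/2 .
\]
Fix a prime $p$, an isomorphism $\Qpb\simeq\C$, and a compact open subgroup $K^p\subseteq G(\widehat{\Z}^p)$. As in \cite[Section~4.1]{Sch}, we assume that $K^p$ is {\em small}: it lies in a principal congruence subgroup of $\Sp_{2n[F:\Q]}$ whose level is at least $3$ and prime to $p$. Let $S$ be a finite set of primes containing $p$ such that $K^p\supseteq G(\Z_\ell)$ for $\ell\notin S$. For a finite place $v$ of $F$, we write $v\notin S$ if its residue characteristic is not in $S$.

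\smallskip

(b) For a compact open subgroup $K\subseteq G(\Q_p)$, let $Y(K)$ be the locally symmetric space of level $K^pK$. It is a smooth connected complex variety of dimension $d$, called a {\em Hilbert--Siegel modular variety}.

\smallskip

(c) Let $\cH$ be the spherical Hecke algebra away from $S$ with coefficients in $\Z_p$. The {\em big Hecke algebra} $\T$ is the closure of the image of $\cH$ in
\[
\prod_{K,W,i}\End H^i(Y(K),W),
\]
where $W$ runs over the continuous representations of $K$ on $\Z_p$-modules of finite cardinality. Thus $\T$ sees all degrees, including the torsion classes and the classes coming from the boundary.
\end{Int}

\begin{Int}\label{results}
{\bf Main results.} (a) Our main result (Theorem~\ref{main}) is that
\[
\text{\em every irreducible component of $\Spec\T$ has characteristic zero and dimension $1+b$.}
\]

(b) As a consequence, $\Spec\T$ is a union of irreducible components of the deformation space of self-dual $N$-dimensional determinants of the Galois group $\Gamma_{F,S}$, and classical points of one fixed level are Zariski dense in it (Corollary~\ref{dense}). This is the analog of the theorem of Gouv\^ea and Mazur for Hilbert--Siegel modular forms.

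\smallskip

(c) The lower bound in part~(a) comes from a counting theorem. At a fixed level there are about $k^b$ eigensystems of weight at most $k$ with cuspidal transfer to $\GL_N$. We show (Theorem~\ref{count}) that an irreducible closed subset of $\Spec\T$ of dimension $1+\delta$ contains only
\[
O\big((k^{b+1}\log k)^{\delta/(\delta+1)}\big)
\]
of them.
\end{Int}

\begin{Int}
{\bf Remarks.} (a) The prime $p$ may be $2$ and may ramify in $F$. The residual Galois representations may be reducible, or even trivial.

\smallskip

(b) Emerton also expects the ring $\T$ itself to be Noetherian. We only know this modulo a nilpotent ideal, which does not affect the dimension.

\smallskip

(c) Like the construction of Galois representations in \cite{Sch}, our proof uses Arthur's classification \cite{Ar} for $\Sp_{2n}$. We refer to \cite{AGIKMS} for its dependence on the twisted weighted fundamental lemma. For $n=1$ the required statements are classical.
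\end{Int}

\begin{Int}
{\bf Relation to earlier work.} (a) For Hilbert modular forms, Pan \cite[Section~3.6]{Pa1} proved the lower bound when $p$ is odd and splits completely in $F$, using the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. For $p$ unramified in $F$ and suitable generic residual representations, it follows from \cite{GN} and \cite{BHHMS}.

\smallskip

(b) In higher rank, the infinite fern was extended to unitary groups by Chenevier \cite{Ch1}, Hellmann--Margerin--Schraen \cite{HMS} and Hernandez--Schraen \cite{HS}. These works study the Zariski closure of the classical points under splitting assumptions at $p$. We are not aware of an earlier proof of the formula for all components when $n\geq 2$, or when $n=1$ and $F\neq\Q$.
\end{Int}

\begin{Int}
{\bf Outline of proofs.} (a) The completed homology $\wt H_d$ carries commuting actions of $\T$ and of an Iwasawa algebra. We show that $t\wt H_d$ has positive rank over the Iwasawa algebra for every non-nilpotent $t\in\T$. For this we multiply one eigenform by polynomials in Scholze's substitutes for the Hasse invariant. We then compare ranks over the Iwasawa algebra with dimensions in large weight, adapting the microlocal method of Ardakov--Wadsley \cite{AW} and Fu \cite{Fu} (see also \cite{GSS}). It follows that each component of $\Spec\T$ carries a positive proportion of all eigenforms.

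\smallskip

(b) An Euler--Poincar\'e argument then produces, on each component, a point which is Steinberg at a place above $p$. There the adjoint Selmer group vanishes by a theorem of Thorne \cite{Th}, which extends \cite{NT}. As in \cite{Al} and \cite{HS}, this gives the upper bound.

\smallskip

(c) For the counting theorem we use the determinant method of Bombieri--Pila \cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}. Rankin--Selberg theory, applied as in \cite{DK} and \cite{Br}, provides an invertible square matrix of Hecke eigenvalues of small height, with one row for each eigensystem. If many eigensystems lie on a subset of small dimension, then its determinant is divisible by a power of $p$ that is too large for its height.
\end{Int}

\begin{Int}
{\bf Plan of the paper.} Section~1 is algebraic: in Section~1.1 we study Iwasawa modules with coefficients of large weight, and in Section~1.2 we estimate determinants.

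In Section~2 we turn to Hilbert--Siegel varieties. Sections~2.1 and~2.2 describe the reduced Hecke algebra and its classical points, and Section~2.3 proves positivity of ranks.

In Section~3 we prove the upper bound (Section~3.1), the counting theorem (Section~3.2) and the dimension formula (Section~3.3).
\end{Int}

\section{Algebraic preliminaries}

\subsection{Iwasawa modules and large weights}

\begin{Emp}\label{weights}
{\bf Families of weights.} (a) For a dominant weight $\la$ of $G_{\Qpb}$, let $V_\la$ be the irreducible representation of highest weight $\la$. It is self-dual. Let $|\la|$ be the largest coordinate of $\la$ in the basis of fundamental weights. We call $\la$ {\em regular} if all its coordinates are positive.

\smallskip

(b) We use two families $\Omega\simeq\N^r$ of weights, each with a parabolic subgroup $P$ of $G_{\Qpb}$.

\quad$\bullet$ The {\em full family} consists of all dominant weights, and $P=B$.

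\quad$\bullet$ The {\em scalar family} is $\N\om$, where $\om$ is $(1,\dots,1)$ on every factor, and $P$ is the Siegel parabolic.

\noindent Set $u:=\dim G/P$. Then $r+u$ equals $b$ in the first case and $1+d$ in the second. By the Weyl dimension formula, $\dim V_\la\ll(1+|\la|)^u$, and the sum of $\dim V_\la$ over $\la\in\Omega$ with $|\la|\leq k$ has exact order $k^{r+u}$.

\smallskip

(c) We call a function $f$ on a subset of $\Omega$ {\em negligible} if $\sum_{|\la|\leq k}|f(\la)|=o(k^{r+u})$. We write $f\approx f'$ if $f-f'$ is negligible. All results of Section~1.1 hold for both families.
\end{Emp}

\begin{Emp}
{\bf Iwasawa algebras.} (a) Let $K_0\subseteq G(\Z_p)$ be the principal congruence subgroup of level $p^3$. It is a uniform pro-$p$ group. For a compact $p$-adic Lie group $K$, the ring $\La(K):=\Z_p[[K]][1/p]$ is Noetherian. If $K$ is uniform, it is a domain, with a skew field of fractions $Q(K)$.

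\smallskip

(b) Let $K\subseteq G(\Q_p)$ be compact open, and let $M$ be a finitely generated $\La(K)$-module. Choose a uniform open subgroup $K'\subseteq K$, and set
\[
\rk_KM:=[K:K']^{-1}\dim_{Q(K')}\big(Q(K')\otimes_{\La(K')}M\big).
\]
This does not depend on $K'$, and $\vol(K)\rk_KM$ does not change when $K$ is replaced by an open subgroup. We call $M$ {\em torsion} if $\rk_KM=0$.
\end{Emp}

\begin{Lem}\label{kernel}
For every non-zero $a\in\La(K_0)$, the function $\la\mapsto\dim\ker(a|V_\la)$ is negligible.
\end{Lem}

\begin{proof}
We extend scalars to $C:=\C_p$ and argue in three steps.

\smallskip

{\bf Step 1.} We claim that $a$ is non-zero on some $V_{j\om}$. The ring $\bigoplus_jV_{j\om}$ is the coordinate ring of the affine cone over a product of Lagrangian Grassmannians. Choose a $C$-point $z$ of this cone which is generic over $\Qpb$. Its stabilizer in $K_0$ is trivial. Hence the functions $g\mapsto f(g^{-1}z)$, where $f\in\bigoplus_jV_{j\om}$, form a unital algebra which separates the points of $K_0$. By the non-archimedean Stone--Weierstrass theorem, it is dense in the continuous functions. The integral of such a function against the measure $a$ is $(af)(z)$, and the claim follows.

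\smallskip

{\bf Step 2.} Realize $V_\la$ as the space of sections of a line bundle on $G/P$, and restrict to the big cell, with its standard integral coordinates $y_1,\dots,y_u$. Since $V_{\la+\la'}=V_\la\cdot V_{\la'}$, this embeds $V_\la$ into the polynomials of degree at most $c|\la|$, for a constant $c\in\N$. The Lie algebra acts by operators
\[
\sum_if_i(y)\partial_i+\sum_j\la_jg_j(y),
\]
where $\la_1,\dots,\la_r$ are the coordinates of $\la\in\Omega$. For elements of $\log K_0$, we have $f_i,g_j\in p^3\cO_C[y]$.

Put $\xi_i:=p\partial_i$, and regard the $\la_j$ as central variables. Let $\mathcal W$ be the Banach algebra of sums $\sum_\al c_\al(\la,y)\xi^\al$, where $c_\al$ tends to zero in the Tate algebra $C\langle\la,y\rangle$. The image of $\log K_0$ in $\mathcal W$ consists of elements of norm at most $|p|^2$. So the exponential gives a continuous homomorphism $K_0\to\mathcal W^\times$, which extends to $\La(K_0)\to\mathcal W$. Let $\sum_\al c_\al\xi^\al$ be the image of $a$.

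For $y_0\in\cO_C^u$, complete $C[y]$ for the norm with orthonormal basis
\[
e_\beta:=(y-y_0)^\beta/(p^{|\beta|}\beta!).
\]
The operator $\xi_i$ lowers the $i$-th index of $e_\beta$ by one (and kills $e_\beta$ if $\beta_i=0$), while $y_i-y_{0,i}$ has norm at most $|p|$. Thus, for each $\la\in\Omega$, the algebra $\mathcal W$ acts on this completion. The resulting action of $\La(K_0)$ on $V_\la$ is the given one, because both are obtained by exponentiating the action of $\log K_0$.

\smallskip

{\bf Step 3.} Let $D\subseteq\Z_p^r$ be the set of $\la$ such that $c_\al(\la,\cdot)=0$ for all $\al$. By Steps~1 and~2, it lies in the zero set of a non-zero convergent power series. So $D$ is closed of measure zero. For $\la\notin D$, let $m(\la)$ be the largest $|\al|$ for which the Gauss norm of $c_\al(\la,\cdot)$ is maximal. The function $m$ is locally constant outside $D$.

Fix $\la\in\Omega\smallsetminus D$. After rescaling, we may assume that the maximal Gauss norm is $1$. Choose $y_0$ such that some $c_\al(\la,y_0)$ is a unit. Modulo the maximal ideal of $\cO_C$, our operator becomes a non-zero polynomial $\Phi(\xi)$ of degree at most $m(\la)$. For $j\in\N$, the reduction of the span of the $e_\beta$ with $|\beta|\leq j$ is dual to $\overline{\F}_p[\xi]/(\xi)^{j+1}$. Multiplication by $\Phi$ on this ring is injective on polynomials of degree at most $j-m(\la)$, so its kernel has dimension at most $m(\la)(j+1)^{u-1}$. The dimension of a kernel can only increase under reduction, hence
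\[
\dim\ker(a|V_\la)\leq m(\la)(c|\la|+1)^{u-1}.
\]

Finally, let $O\supseteq D$ be a compact open set of measure less than $\epsilon$. Since $m$ is bounded outside $O$, the weights $\la\notin O$ with $|\la|\leq k$ contribute $O_\epsilon(k^{r+u-1})$ to our sum. For large $k$, the weights in $O$ contribute $O(\epsilon k^{r+u})$. As $\epsilon>0$ is arbitrary, we are done.
\end{proof}

\begin{Prop}\label{approx}
Let $K\subseteq G(\Q_p)$ be compact open, let $Z$ be its intersection with the center of $G(\Q_p)$, and let $M$ be a finitely generated $\La(K)$-module.

\smallskip

(a) We have $\dim H_j(K,M\otimes V_\la)\approx0$ for all $j>0$, and also for $j=0$ if $M$ is torsion.

\smallskip

(b) On the set of $\la$ such that $Z$ acts trivially on $V_\la$, we have
\[
\dim H_0(K,M\otimes V_\la)\approx|Z|\cdot\rk_K(M^Z)\cdot\dim V_\la .
\]
\end{Prop}

\begin{proof}
(a) The homology of $K$ is a direct summand of that of an open subgroup. So we may assume that $K\subseteq K_0$ is uniform, and we set $\La:=\La(K)$. For $M=\La/\La a$ with $a\neq0$, the assertion follows from Lemma~\ref{kernel}. Every torsion module is a quotient of a finite sum of such modules, with torsion kernel, so the torsion case follows by induction on $j$. A general $M$ has a free submodule with torsion quotient.

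\smallskip

(b) A finite normal subgroup of $K$ is centralized by an open subgroup, which is Zariski dense in $G$. Hence $\overline K:=K/Z$ has no non-trivial finite normal subgroups. By \cite[Theorem~A]{AB}, the ring $\F_p[[\overline K]]$ is then prime, and therefore so is $\La(\overline K)$.

Let $K'\subseteq K$ be a uniform open normal subgroup. The Ore localization $Q(K')\otimes_{\La(K')}\La(\overline K)$ is prime and Artinian, so it is simple, and its finitely generated modules are classified by their dimension. Therefore there is a map $\La(\overline K)^i\to(M^Z)^j$ with torsion kernel and cokernel, where $j\geq1$ and $i/j=|Z|\rk_K(M^Z)$. The assertion now follows from part~(a).
\end{proof}

\subsection{A lemma on determinants}

We normalize the valuation on $\Qpb$ by $\val(p)=1$.

\begin{Lem}\label{det}
Let $E$ be a complete Noetherian local domain of characteristic zero and dimension $1+\delta$, with finite residue field of characteristic $p$, and let $J\subseteq E$ be an open ideal. Then there is a constant $c$ with the following property.

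Consider a square matrix over $\Zpb$ with determinant $\Delta\neq0$. Assume that $m$ of its rows have the form $(x_i(h_j))_j$, where $h_j\in E$, and $x_1,\dots,x_m:E\to\Zpb$ are continuous homomorphisms with $x_i(J)\subseteq p\Zpb$. Then
\[
m\leq c\,(1+\val\Delta)^{\delta/(\delta+1)} .
\]
\end{Lem}

\begin{proof}
Choose a system of parameters $p,w_1,\dots,w_\delta$ of $E$ with all $w_i\in J$. Then $E$ is generated over $\Z_p[[w_1,\dots,w_\delta]]$ by finitely many elements $e_1,\dots,e_s$. If $\delta=0$, the linear independence of the rows gives $m\leq s$. Assume that $\delta>0$.

Each $h_j$ is a convergent $\Z_p$-linear combination of the elements $e_lw^\al$. So every $m\times m$ minor in our $m$ rows is a convergent $\Z_p$-linear combination of determinants with columns $(x_i(e_lw^\al))_i$, for $m$ distinct pairs $(l,\al)$. Such a column is divisible by $p^{|\al|}$, and at most $m/2$ pairs satisfy $|\al|<(m/2s)^{1/\delta}-1$. Expanding $\Delta$ along the $m$ rows, we get
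\[
\val\Delta\geq\tfrac m2\big((m/2s)^{1/\delta}-1\big),
\]
which implies the assertion.
\end{proof}

\section{Hecke algebras of Hilbert--Siegel modular varieties}

\subsection{The reduced Hecke algebra}

\begin{Emp}\label{hol}
{\bf Holomorphic forms.} (a) Let $S_k(K)$ be the space of holomorphic cusp forms of parallel scalar weight $k\geq n+1$ and level $K^pK$. Such forms generate holomorphic discrete series, so there is an $\cH$-equivariant embedding
\begin{equation}\label{embed}
S_k(K)\hookrightarrow H^d(Y(K),V_{(k-n-1)\om}).
\end{equation}
Thus every eigenform $\varphi$ defines a continuous homomorphism $x_\varphi:\T\to\Zpb$. Let $A$ be the image of $\T$ in $\prod_\varphi\Zpb$, the product being taken over all eigenforms, for all $k\geq n+1$ and all $K$. It is a reduced, $\Z_p$-flat profinite ring.

\smallskip

(b) For $v\notin S$, let $q_v$ be the cardinality of the residue field, and let $Q_v\in\cH[X]$ be the characteristic polynomial of the Satake parameter in the standard representation of $\mathrm{SO}_N$. The coefficients of the $Q_v$ generate $\cH$.

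\smallskip

(c) Let $I\subseteq\T$ be the annihilator of $H^*(Y(K_0),\F_p)$. It is an open ideal.
\end{Emp}

\begin{Emp}\label{scholze}
{\bf Results of Scholze.} We use the following statements from \cite{Sch}.

\smallskip

(a) Every element of $\varinjlim_KH^i_c(Y(K),\Z/p^s)$ is killed by the preimage in $\cH$ of some open ideal of $A$ (see \cite[Theorem~4.3.1]{Sch}).

\smallskip

(b) There is a continuous $N$-dimensional determinant $\mathsf D$ of $\Gamma_{F,S}$ with values in $A$, such that the characteristic polynomial of Frobenius at each $v\notin S$ is $Q_v$ (see \cite[Section~5.1]{Sch}, up to a Tate twist). By the Chebotarev theorem, $\mathsf D$ is self-dual.

\smallskip

(c) Let $X_K$ be the compactification of $Y(K)$ from \cite[Section~4.1]{Sch}, viewed as an adic space over $C=\C_p$. Its normalization is the minimal compactification. On the perfectoid limit $X_\infty$ of the $X_K$, the Hodge line bundle has finitely many sections $s_0,s_1,\dots$ without common zeros, pulled back by the Hodge--Tate period map. They are compatible with the action of $G(\A_f^p)$ (see \cite[Theorem~4.1.1]{Sch}).

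\smallskip

(d) For every $a\geq1$ and all sufficiently small $K$, the space $X_K$ has a flat projective formal model $\mathfrak X$ over $\cO_C$, and the Hodge bundle has an ample model $\mathfrak L$ on it, with the following properties. The pullback of $\mathfrak L$ to $X_\infty$ is the lattice generated by the $s_i$, and the reductions of the $s_i$ modulo $p^a$ come from sections $\overline s_i$ which generate $\mathfrak L/p^a$ (see \cite[Lemma~2.1.1 and the proof of Theorem~4.3.1]{Sch}).
\end{Emp}

\begin{Lem}\label{reduced}
(a) The kernel of $\T\to A$ is a nilpotent ideal. In particular, $A=\T_{\mathrm{red}}$.

\smallskip

(b) The ring $A$ is a finite product of complete Noetherian local rings with finite residue fields.
\end{Lem}

\begin{proof}
(a) Fix $K$, $W$ and $i\leq2d$. By the Hochschild--Serre spectral sequence, the finite module $H^i_c(Y(K),W)$ has a filtration of length at most $2d+1$, whose graded pieces are subquotients of the groups
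\[
H^j\big(K,\varinjlim_{K'}H_c^{i-j}(Y(K'),W)\big).
\]
A continuous cochain takes finitely many values. So, by Section~\ref{scholze}(a), there is an open ideal of $A$ whose preimage $J\subseteq\cH$ satisfies $J^{2d+1}H^i_c(Y(K),W)=0$. Since $-1$ lies in the Weyl group, all spherical double cosets are stable under inversion. Hence Poincar\'e duality gives the same statement for $H^i(Y(K),W)$. The closure of $J$ in $\T$ contains the kernel of $\T\to A$, so the $(2d+1)$-st power of this kernel is zero.

\smallskip

(b) By Shapiro's lemma, each $x_\varphi$ occurs in the cohomology of $Y(K_0)$ with coefficients in some lattice. As $K_0$ is a pro-$p$ group, the reduction of this lattice is an iterated extension of trivial representations. So $I$ maps to topologically nilpotent elements of $A$. Since $A/IA$ is finite, $A$ is a finite product of local profinite rings.

Let $R$ be the product, over the maximal ideals of $A$, of the universal rings for self-dual deformations of the reductions of $\mathsf D$. It is Noetherian by \cite[Section~3]{Ch2}. The image of the map $R\to A$ defined by $\mathsf D$ is compact and contains the image of $\cH$, so this map is surjective.
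\end{proof}

\subsection{Classical points}

\begin{Emp}\label{auto}
{\bf Automorphic input.} Let $\la$ be a regular weight. We write $H^d_!$ for the image of $H^d_c$ in $H^d$.

\smallskip

(a) There is a Hecke-equivariant decomposition
\[
H^d_!(Y(K),V_\la)\simeq\bigoplus_\pi\pi_f^{K^pK},
\]
where $\pi$ runs, with multiplicities, over the cuspidal representations such that $\pi_\infty$ is a discrete series with the infinitesimal character of $V_\la$ (see \cite{BW}, \cite{LS}). Each $\pi$ which contributes defines a homomorphism $x:A\to\Zpb$, called a {\em classical point}. Let $\rho_x$ be the semisimple representation with determinant $x\circ\mathsf D$.

\smallskip

(b) By \cite[Theorem~1.5.2]{Ar} and the regularity of $\la$, the parameter of $\pi$ is an isobaric sum $\Pi_x$ of self-dual cuspidal representations, of total rank $N$. It depends only on $x$, and its infinitesimal character is the transfer of that of $V_\la$. It is tempered at all places (see \cite{Cl}, \cite{Ca1}). The discrete automorphic representations with this parameter have multiplicity one, and their local components lie in packets of cardinality at most $2^N$. We call $x$ {\em stable} if $\Pi_x$ is cuspidal.

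\smallskip

(c) The representation $\rho_x$ is the direct sum of the Galois representations attached to the summands of $\Pi_x$. In particular, $x$ is stable if $\rho_x$ is irreducible. For stable $x$, the representation $\rho_x$ is de Rham with distinct Hodge--Tate weights at each embedding. Moreover, at every finite place $v$, including those above $p$, its Frobenius-semisimplified Weil--Deligne representation is the parameter of $\Pi_{x,v}$ (see \cite[Theorem~2.1.1]{BLGGT}, \cite{Ca1}, \cite{Ca2}).

\smallskip

(d) If $\pi_v$ is the Steinberg representation for some finite $v$, then $x$ is stable and $\Pi_{x,v}$ is the Steinberg representation (see \cite[Section~2]{KS}).
\end{Emp}

\begin{Emp}
{\bf Notation.} For $k\geq2$, let $\Sigma_k$ be the set of stable points which occur in
\[
\mathcal V_k:=\bigoplus_{\la\text{ regular},\ |\la|\leq k}H^d_!(Y(K_0),V_\la).
\]
In what follows, all constants are independent of $k$ and of $x\in\Sigma_k$.
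\end{Emp}

\begin{Lem}\label{sigma}
(a) We have $|\Sigma_k|\ll k^b$, and the eigenspace of each $x\in\Sigma_k$ in $\mathcal V_k$ has bounded dimension.

\smallskip

(b) The conductors of the representations $\Pi_x$, $x\in\Sigma_k$, are bounded.

\smallskip

(c) The polynomials $x(Q_v)$ have algebraic coefficients, and the collection of families $(x(Q_v))_{v\notin S}$, $x\in\Sigma_k$, is stable under $\mathrm{Gal}(\overline\Q/\Q)$.

\smallskip

(d) There is $c\in\N$ such that $q_v^{ck}\al$ is an algebraic integer for all $x\in\Sigma_k$, $v\notin S$ and roots $\al$ of $x(Q_v)$.

\smallskip

(e) We have $x(I)\subseteq p\Zpb$ for all $x\in\Sigma_k$.
\end{Lem}

\begin{proof}
(a) Since $Y(K_0)$ has the homotopy type of a finite complex, we have $\dim\mathcal V_k\ll k^b$. A point $x$ determines $\la$ and the components $\pi_v$ with $v\notin S$. By Section~\ref{auto}(b), it therefore comes from boundedly many $\pi$. Finally, $\dim\pi_f^{K^pK_0}$ is bounded by Bernstein's uniform admissibility theorem.

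\smallskip

(b) By Section~\ref{auto}(c), each $\Pi_x$ is unramified outside $S$. Let $v$ lie over $S$, and let $K_v\subseteq K^pK_0$ be a compact open subgroup of $\Sp_{2n}(F_v)$. By \cite[Corollary~2.1.2]{Ar}, the function $1_{K_v}$ is a transfer of some test function $\wt f$ on twisted $\GL_N(F_v)$. By \cite[Theorem~2.2.1]{Ar}, the twisted trace of $\wt f$ on $\Pi_{x,v}$ is the sum of the traces of $1_{K_v}$ over the local packet. This sum is positive. Hence $\Pi_{x,v}$ has vectors fixed by an open subgroup which depends only on $\wt f$, and this bounds its conductor.

\smallskip

(c) The space $\mathcal V_k$, with its action of double cosets, is defined over $\Q$. So the conjugate of $x$ by a field automorphism $\sigma$ again occurs in $\mathcal V_k$. By \cite[Th\'eor\`eme~3.13]{Cl}, the conjugate $\Pi_x^\sigma$ exists and is cuspidal. As $N$ is odd, its Satake polynomials are the $\sigma(x(Q_v))$. Thus the conjugate point is stable by strong multiplicity one.

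\smallskip

(d) Let $T_{v,j}$, for $0\leq j\leq n$, be the double coset of the coweight $(1^j,0^{n-j})$. By the formula for the inverse Satake transform, the coefficients of $Q_v$ are combinations of the $T_{v,j}$ with coefficients in $q_v^{-c'}\Z$, where $c'$ depends only on $n$. For a prime $\ell$, the standard $\ell$-adic lattice in $V_\la$ defines a lattice in the cohomology. It is preserved by $T_{v,j}$ if $v\nmid\ell$. If $v\mid\ell$, it is preserved by $q_v^{c''k}T_{v,j}$, where $c''$ depends only on $n$ and $F$, because the weights of $V_\la$ have size $O(k)$. So $q_v^{c''k}x(T_{v,j})$ is an algebraic integer, and the assertion follows.

\smallskip

(e) (Compare \cite{Pa2}.) The group $K_0$ acts trivially on the reduction modulo $p$ of the standard lattice $V_\la^\circ$. Hence $I$ kills $H^d(Y(K_0),V_\la^\circ/p)$, which contains $H^d(Y(K_0),V_\la^\circ)/p$.
\end{proof}

\subsection{Positivity of ranks}

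\begin{Emp}
{\bf Completed homology.} Set $\wt H_i:=(\varprojlim_KH_i(Y(K),\Z_p))[1/p]$. It carries commuting actions of $\T$ and $G(\Q_p)$, and it is finitely generated over every $\La(K)$. For each algebraic representation $V$, there is a Hecke-equivariant spectral sequence (see \cite{CE})
\[
H_j(K,\wt H_i\otimes V)\Longrightarrow H_{i+j}(Y(K),V).
\]
\end{Emp}

\begin{Lem}\label{compare}
Let $t\in\T$, let $K\subseteq G(\Q_p)$ be compact open, and let $U$ be an algebraic representation of $G$ over $\Q_p$. Then, for both families of weights,
\[
\dim tH^d(Y(K),U\otimes V_\la)\approx\dim H_0(K,t\wt H_d\otimes U\otimes V_\la).
\]
For the full family, the same holds with $H^d_!$ in place of $H^d$.
\end{Lem}

\begin{proof}
Put $V:=U\otimes V_\la$. Since $V$ is self-dual, $t$ has the same rank on $H^d(Y(K),V)$ and on $H_d(Y(K),V)$. By Proposition~\ref{approx}(a), the edge map $H_0(K,\wt H_d\otimes V)\to H_d(Y(K),V)$ has negligible kernel and cokernel. The action of $t$ on its source factors as
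\[
H_0(K,\wt H_d\otimes V)\twoheadrightarrow H_0(K,t\wt H_d\otimes V)\to H_0(K,\wt H_d\otimes V).
\]
The kernel of the second map is a quotient of $H_1(K,(\wt H_d/t\wt H_d)\otimes V)$, so it is negligible as well.

It remains to show that, for the full family, the cohomology of the Borel--Serre boundary is negligible. The cohomology of the face attached to a proper parabolic subgroup with nilradical $\mathfrak n$ has dimension $O(\dim H^*(\mathfrak n,V))$. By Kostant's theorem and the Weyl dimension formula for the Levi subgroup, this is $O((1+|\la|)^{u-1})$.
\end{proof}

The next result allows us to treat each irreducible component separately.

\begin{Thm}\label{rank}
If $t\in\T$ has non-zero image in $A$, then $t\wt H_d$ is not torsion.
\end{Thm}

\begin{proof}
Choose a holomorphic cuspidal eigenform $\varphi$, of weight $k_0\geq n+1$, such that $x:=x_\varphi$ satisfies $x(t)\neq0$. We work over $C$, in the notation of Section~\ref{scholze}(c),(d). Give the Hodge bundle on $X_\infty$ the metric for which $\max_i|s_i|=1$, and let $\|\cdot\|$ be the supremum norm on sections of its powers, taken away from the boundary. It is finite on modular forms. By Section~\ref{scholze}(c), the elements of $\cH$ commute with multiplication by the $s_i$ and do not increase this norm.

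\smallskip

{\bf Step 1.} Apply Section~\ref{scholze}(d) with $a=1$. The $\overline s_i$ define a morphism from the special fiber of $\mathfrak X$ to a projective space, which is finite because $\mathfrak L$ is ample. Let $\eta$ be a generic point of a $d$-dimensional component of the special fiber. After renumbering, $\overline s_0(\eta)\neq0$, and $\overline s_1/\overline s_0,\dots,\overline s_d/\overline s_0$ are algebraically independent over $\overline\F_p$ at $\eta$.

Choose a rank one point $z\in X_\infty$ which specializes to $\eta$. For every $m\geq1$ and every homogeneous polynomial $\Phi$ of Gauss norm $1$, we have
\begin{equation}\label{gauss}
|\Phi(s_0^m,\dots,s_d^m)(z)|=1 .
\end{equation}
At every sufficiently deep finite level, the residue field of the valuation $z$ has transcendence degree $d$ over $\overline\F_p$. So $z$ lies on no subvariety of smaller dimension. As the $Y(K)$ are connected, $z$ is not on the boundary, and $\varphi(z)\neq0$.

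\smallskip

{\bf Step 2.} Choose $a$ such that $|p|^a\|\varphi\|<|x(t)|\,|\varphi(z)|$. Apply Section~\ref{scholze}(d) for this $a$, with $K$ uniform and so small that $\varphi\in S_{k_0}(K)$. For large $m$ we have $H^1(\mathfrak X,\mathfrak L^m)=0$. Hence the $\overline s_i^{\,m}$ lift to modular forms $f_i$ of weight $m$ and level $K^pK$ such that $\|f_i-s_i^m\|\leq|p|^a$.

Let $\Phi$ be homogeneous of degree $j$ and of Gauss norm $1$. Then $\Phi(f_0,\dots,f_d)\varphi\in S_{k_0+mj}(K)$, and for every $T\in\cH$ we have
\[
\big\|T\big(\Phi(f_0,\dots,f_d)\varphi\big)-x(T)\Phi(s_0^m,\dots,s_d^m)\varphi\big\|\leq|p|^a\|\varphi\| .
\]
By continuity, this also holds for $T=t$. Evaluating at $z$ and using \eqref{gauss}, we get $t(\Phi(f_0,\dots,f_d)\varphi)\neq0$. Therefore
\[
\dim tS_{k_0+mj}(K)\geq\binom{j+d}{d}\quad\text{for all }j\geq0 .
\]

{\bf Step 3.} By Step~2 and \eqref{embed}, the function $\la\mapsto\dim tH^d(Y(K),V_\la)$ is not negligible on the scalar family. By Lemma~\ref{compare} and Proposition~\ref{approx}(a), the module $t\wt H_d$ cannot be torsion.
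\end{proof}

\begin{Cor}\label{proportion}
If $t\in\T$ has non-zero image in $A$, then $\dim t\mathcal V_k\gg k^b$ for large $k$.
\end{Cor}

\begin{proof}
Apply Lemma~\ref{compare} and Proposition~\ref{approx}(b) to $K_0$ and the full family. The rank is positive by Theorem~\ref{rank}, and the non-regular weights contribute $O(k^{b-1})$.
\end{proof}

\section{Application to the dimension conjecture}

\subsection{The upper bound}

Fix a place $v$ of $F$ above $p$. We call a classical point {\em Steinberg} if it comes from a representation $\pi$ such that $\pi_v$ is the Steinberg representation.

\begin{Prop}\label{steinberg}
If $t\in\T$ has non-zero image in $A$, then $x(t)\neq0$ for some Steinberg point $x$.
\end{Prop}

\begin{proof}
Let $Z=\{\pm1\}$ be the center of $\Sp_{2n}(F_v)$. By Theorem~\ref{rank}, the module $M:=(t\wt H_d\otimes U)^Z$ is not torsion either for $U=\Q_p$ or for $U=F_v^{2n}$. Fix such a $U$. The number $\kappa:=\vol(K)\rk_KM$ is positive and independent of $K$.

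Fix a uniform open subgroup $K^v$ of the product of the factors of $G(\Q_p)$ other than $\Sp_{2n}(F_v)$. For each face $\sigma$ of an alcove in the building of $\Sp_{2n}(F_v)$, let $P_\sigma$ be its parahoric subgroup, and set $K_\sigma:=P_\sigma\times K^v$. Consider the weights of the full family for which $Z$ acts trivially on $V_\la$. On this set, Lemma~\ref{compare} and Proposition~\ref{approx}(b) give
\[
\sum_\sigma(-1)^{\dim\sigma}\dim tH^d_!(Y(K_\sigma),U\otimes V_\la)\approx
2\kappa\Big(\sum_\sigma\frac{(-1)^{\dim\sigma}}{\vol(K_\sigma)}\Big)\dim V_\la .
\]
The sum in parentheses is non-zero, because the Euler--Poincar\'e measure of $\Sp_{2n}(F_v)$ is non-zero (see \cite[Section~3]{Se}). So the left-hand side is non-zero for some $\la$ with all coordinates at least $2$. For this $\la$, all irreducible summands of $U\otimes V_\la$ have regular highest weight.

By Section~\ref{auto}(a), we obtain a representation $\pi$ whose classical point satisfies $x(t)\neq0$, and such that $\sum_\sigma(-1)^{\dim\sigma}\dim\pi_v^{P_\sigma}\neq0$. By a theorem of Casselman (see \cite[Section~2]{Ko}), the unitary representation $\pi_v$ is then trivial or Steinberg. In the first case $\pi$ would be trivial by strong approximation, which is impossible.
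\end{proof}

Recall the surjection $R\to A$ from the proof of Lemma~\ref{reduced}(b).

\begin{Prop}\label{tangent}
The tangent space of $\Spec R[1/p]$ at a Steinberg point $x$ has dimension at most $b$.
\end{Prop}

\begin{proof}
Put $\rho:=\rho_x$. By Section~\ref{auto}(c),(d), the monodromy operator of $\rho$ at $v$ is a single Jordan block, and it remains so over finite extensions of $F_v$. Hence the restriction of $\rho$ to any open subgroup is indecomposable. Being semisimple, it is irreducible. So the identity component of the Zariski closure of the image of $\rho$ acts irreducibly, and then so does its derived group. It follows that $\rho$ stays irreducible over every abelian extension of $F$.

As $\rho$ is irreducible, self-dual and of odd dimension, it is orthogonal. Let $\fs:=\mathfrak{so}(\rho)\subseteq\End(\rho)$. Deformations of the determinant of $\rho$ in characteristic zero are the same as deformations of $\rho$ (see \cite{Ch2}). Duality acts on $H^1(\Gamma_{F,S},\End\rho)$ through $X\mapsto-X^*$. Therefore our tangent space embeds into $H^1(\Gamma_{F,S},\fs)$.

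Let $L/F$ be a CM quadratic extension, with character $\chi$. The base change of $\Pi_x$ to $L$ is cuspidal, regular algebraic and conjugate self-dual, and its Galois representation is irreducible over $L(\zeta_{p^\infty})$. Under these assumptions, \cite[Theorem~1]{Th} asserts that the Bloch--Kato Selmer group over $F$ of its adjoint representation vanishes. In our case this adjoint representation is $\fs\oplus(\mathrm{Sym}^2\rho\otimes\chi)$. So $H^1_f(F,\fs)=0$, and we get an embedding
\[
H^1(\Gamma_{F,S},\fs)\hookrightarrow\bigoplus_{w\mid S}H^1(F_w,\fs)/H^1_f(F_w,\fs).
\]

Since $\Pi_{x,w}$ is generic, there are no non-zero maps $\rho\to\rho(1)$ over $F_w$ (see \cite[Section~1]{Al}). By local duality, $H^2(F_w,\fs)=0$. By the local Euler characteristic formula, the summands with $w\nmid p$ vanish. For $w\mid p$, note that $\dim\fs=2n^2+n$, and that $\fs$ has exactly $n^2$ negative Hodge--Tate weights at each embedding. So the Bloch--Kato dimension formula shows that the summand has dimension $(n^2+n)[F_w:\Q_p]$. These numbers add up to $b$.
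\end{proof}

\subsection{Counting classical points}

\begin{Emp}
{\bf Schur operators.} Let $\mu=(\mu_v)_{v\notin S}$ be a family of partitions with at most $N$ parts, almost all of them empty. Set $\|\mu\|:=\prod_vq_v^{|\mu_v|}$. It is an integer prime to $p$. Let $h_\mu\in\cH$ be the product over $v$ of the Schur polynomials $s_{\mu_v}$, evaluated at the roots of $Q_v$. It is a polynomial over $\Z$ in the coefficients of the $Q_v$.

For $x\in\Sigma_k$, the roots of $x(Q_v)$ have complex absolute value $1$. Hence $|x(h_\mu)|\leq\|\mu\|^N$, and for $x,x'\in\Sigma_k$ the Cauchy identity gives
\begin{equation}\label{cauchy}
L^S(s,\Pi_x\times\Pi_{x'}^\vee)=\sum_\mu x(h_\mu)\overline{x'(h_\mu)}\,\|\mu\|^{-s}\qquad(\operatorname{Re}s>1).
\end{equation}
\end{Emp}

\begin{Lem}\label{independent}
There is a constant $c$ such that, for large $k$, the vectors $(x(h_\mu))_{\|\mu\|\leq k^c}$, $x\in\Sigma_k$, are linearly independent.
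\end{Lem}

\begin{proof}
Fix a smooth function $\psi\geq0$, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. For $X\geq1$, consider the Gram matrix
\[
g(x,x'):=\sum_\mu x(h_\mu)\overline{x'(h_\mu)}\,\psi(\|\mu\|/X).
\]

Assume that $x\neq x'$. Then $\Pi_x$ and $\Pi_{x'}$ are distinct cuspidal representations with trivial central character, so the function \eqref{cauchy} is entire. It has finite order in vertical strips (see \cite{GS}). Its conductor is bounded by Lemma~\ref{sigma}(b) and \cite{BH}, and its archimedean parameters are $O(k)$. Temperedness, the functional equation and the Phragm\'en--Lindel\"of principle therefore bound it by $(k(2+|s|))^{c_1}$ for $0\leq\operatorname{Re}s\leq2$, with a constant $c_1$. Applying Mellin inversion and moving the contour to $\operatorname{Re}s=0$, we get $g(x,x')\ll k^{c_1}$, uniformly in $X$.

To bound $g(x,x)$ from below, keep only those $\mu$ for which every $\mu_v$ has $N$ equal parts $j_v\geq0$. They correspond to the ideals $\mathfrak a=\prod_vv^{j_v}$ prime to $S$, and satisfy $x(h_\mu)=1$ and $\|\mu\|=|\cO_F/\mathfrak a|^N$. Hence $g(x,x)\gg X^{1/N}$ for large $X$.

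Since $|\Sigma_k|\ll k^b$, the Gram matrix for $X=k^{N(c_1+b+1)}$ is strictly diagonally dominant when $k$ is large. So it is invertible.
\end{proof}

\begin{Thm}\label{count}
Let $\fq\subseteq A$ be a prime ideal not containing $p$, and let $\dim A/\fq=1+\delta$. Then
\[
\#\{x\in\Sigma_k\mid x(\fq)=0\}\ll_{\fq}(k^{b+1}\log k)^{\delta/(\delta+1)} .
\]
\end{Thm}

\begin{proof}
We may assume that $k$ is large. Put $M:=|\Sigma_k|$. By Lemma~\ref{independent}, there are $\mu_1,\dots,\mu_M$ with $\log\|\mu_j\|\ll\log k$ such that
\[
\Delta:=\det\big(x(h_{\mu_j})\big)_{x\in\Sigma_k,\,1\leq j\leq M}\neq0 .
\]
Let $c$ be as in Lemma~\ref{sigma}(d). Since Schur polynomials are homogeneous, each $\|\mu\|^{ck}x(h_\mu)$ is an algebraic integer. Hence so is $\Delta':=\Delta\prod_j\|\mu_j\|^{ck}$. By Lemma~\ref{sigma}(c), the group $\mathrm{Gal}(\overline\Q/\Q)$ permutes the rows of our matrix, so $(\Delta')^2$ is a non-zero rational integer. Therefore
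\[
\val\Delta=\val\Delta'\leq\frac{\log|\Delta'|}{\log p}\ll\log M!+\sum_j(ck+N)\log\|\mu_j\|\ll k^{b+1}\log k .
\]

Now apply Lemma~\ref{det} to the ring $E=A/\fq$, the image $J$ of the ideal $I$, and the rows indexed by those $x$ which vanish on $\fq$. Its assumption on $J$ holds by Lemma~\ref{sigma}(e).
\end{proof}

\subsection{The dimension formula}

\begin{Thm}\label{main}
In the situation of Section~\ref{setup}, the nilradical of $\T$ is nilpotent, the ring $\T_{\mathrm{red}}$ is Noetherian and flat over $\Z_p$, and every irreducible component of $\Spec\T$ has dimension
\[
1+\dim B=1+n(n+1)[F:\Q].
\]
\end{Thm}

\begin{proof}
The first two assertions follow from Lemma~\ref{reduced} and Section~\ref{hol}(a). Let $\fq$ be a minimal prime of $A=\T_{\mathrm{red}}$. By flatness, $p\notin\fq$. Write $\dim A/\fq=1+\delta$, and choose $t\in A\smallsetminus\fq$ lying in all the other minimal primes. Then every point $x$ with $x(t)\neq0$ vanishes on $\fq$.

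\smallskip

{\bf Step 1.} By Proposition~\ref{steinberg}, there is a Steinberg point $x_0$ with $x_0(t)\neq0$. The local domain $A/\fq$ is catenary, and $A/\ker x_0$ has dimension one. So the local ring of $A/\fq$ at $x_0$ has dimension $\delta$. It is a quotient of the local ring of $R[1/p]$ at $x_0$, hence $\delta\leq b$ by Proposition~\ref{tangent}.

\smallskip

{\bf Step 2.} We saw in the proof of Proposition~\ref{tangent} that $\rho_{x_0}$ is irreducible. Choose $g_1,\dots,g_{N^2}\in\Gamma_{F,S}$ whose images span $\End(\rho_{x_0})$, and set
\[
t':=t\cdot\det\big(\tr\mathsf D(g_ig_j)\big)_{i,j}\in A .
\]
Then $x_0(t')\neq0$. If a classical point $x$ satisfies $x(t')\neq0$, then $x(\fq)=0$, and the $\rho_x(g_i)$ span $\End(\rho_x)$. So $\rho_x$ is irreducible, and $x$ is stable by Section~\ref{auto}(c).

\smallskip

{\bf Step 3.} By Corollary~\ref{proportion}, we have $\dim t'\mathcal V_k\gg k^b$. The space $t'\mathcal V_k$ is the sum of the eigenspaces of the points $x$ with $x(t')\neq0$. By Step~2, these points lie in $\Sigma_k$ and vanish on $\fq$. By Lemma~\ref{sigma}(a), their eigenspaces have bounded dimension. So Theorem~\ref{count} gives
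\[
k^b\ll\#\{x\in\Sigma_k\mid x(\fq)=0\}\ll(k^{b+1}\log k)^{\delta/(\delta+1)} .
\]
Letting $k\to\infty$, we get $b(\delta+1)\leq(b+1)\delta$, that is, $\delta\geq b$.
\end{proof}

\begin{Cor}\label{dense}
The closed subset $\Spec\T\subseteq\Spec R$ is a union of irreducible components, and the stable classical points of level $K^pK_0$ are Zariski dense in it.
\end{Cor}

\begin{proof}
Let $\fq$ and $x_0$ be as in the proof of Theorem~\ref{main}. The local ring of $R[1/p]$ at $x_0$ has embedding dimension at most $b$, and it surjects onto the local ring of $A/\fq$ at $x_0$, which has dimension $b$. So it is regular, and this surjection is an isomorphism. Hence the preimage of $\fq$ in $R$ is a minimal prime.

By Step~3 of the same proof, $\Spec A/\fq$ contains $\gg k^b$ points of $\Sigma_k$. By Theorem~\ref{count}, each of its proper closed subsets contains only $o(k^b)$ of them.
\end{proof}

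\end{document}
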